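\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\ZZ{\mathcal{Z}}
\def\K{\mathsf{K}}
\def\G{\mathsf{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Borel summability of irregular conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct irregular conformal blocks of the Virasoro algebra as holomorphic functions for every central charge $c>25$, on the sphere with any number of irregular points of any integer rank. The formal blocks are shown to be their Gevrey expansions, uniformly in each Stokes chamber, and to be Borel summable when the critical values are collinear. In particular, we sum blocks attached to the Painlev\'e equations II, III, IV and V.
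\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Conformal blocks of the Virasoro algebra, introduced by Belavin-Polyakov-Zamolodchikov \cite{BPZ}, are the holomorphic constituents of two-dimensional conformal field theory. Motivated by the AGT correspondence \cite{AGT}, Gaiotto \cite{G} and Gaiotto-Teschner \cite{GT} extended them to irregular singularities, where highest weight vectors are replaced by coherent states. Ikeda-Shamoto \cite{IS} gave an algebraic language for such states and their vertex operators, and the formal theory is now well developed \cite{N1,N2,IILZ}.

Near an irregular singularity, however, the theory yields only formal series, which diverge in general. The aim of this paper is to prove that, for $c>25$, these series are the expansions of canonical holomorphic functions, which can be recovered from them by Borel summation.

We recall the series and the problem in Section \ref{intro formal}, state the results in Section \ref{intro main}, and outline the construction in Section \ref{intro method}.

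\subsection{Formal blocks and the problem of summation}\label{intro formal}
Put $Q=b+b^{-1}$ and $c=1+6Q^2$. Let $W(x)$ be a rational function with a pole at $\infty$. A pole of order $r$ represents an irregular point of rank $r$, and its polar coefficients are the internal parameters of a coherent state in the sense of \cite{IS}. Let $P\subset\C$ be a finite set containing the finite poles, and attach a momentum $\alpha_z$ to each $z\in P$. The points of $P$ which are not poles are called \textit{regular punctures}. They carry the conformal weights $\Delta_z=\alpha_z(Q-\alpha_z)$.

The free field realization produces conformal blocks which are, up to an elementary factor, the screening integrals
\begin{equation}\label{DF}
\int\prod_{i<j}(x_i-x_j)^{-2b^2}\prod_i\Big(e^{-W(x_i)}\prod_{z\in P}(x_i-z)^{-2b\alpha_z}\,dx_i\Big).
\end{equation}
We call the critical points of $W$ and the regular punctures the \textit{nodes} $z_a$, and put $v_a=W(z_a)$. Integrate $N_a$ of the variables along the steepest descent path of $z_a$, replace $W$ by $tW$, and let $t\to\infty$. After division by the leading term, we obtain a series
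\[
\widehat\F(t)=1+\sum_{j\geq1}\F_j\,t^{-j}
\]
whose coefficients are polynomials in the $N_a$. For arbitrary complex $N_a$, this is the \textit{formal irregular conformal block} (Definition \ref{def formal}; see \cite{GT,NR}). The $N_a$ play the role of the intermediate momenta. Four cases have exactly two nodes:
\begin{equation}\label{four}
(W,P)=(x^3-3x,\emptyset),\quad (x+x^{-1},\{0\}),\quad (x^2,\{1\}),\quad (x,\{0,1\}).
\end{equation}
They correspond to the Painlev\'e equations II, III, IV and V \cite{BLMST}. The last two are the blocks which Nagoya \cite{N1} defined by irregular vertex operators (Proposition \ref{nagoya}).

Gaiotto-Teschner \cite{GT} proposed that the formal blocks are asymptotic to genuine conformal blocks, one family for each Stokes sector, obtained by raising the screening charges to complex powers. For non-negative integers $N_a$ this is classical asymptotic analysis. At $c=1$, the series appear in the expansions of Painlev\'e tau functions \cite{N1,BLMST,NN}, where isomonodromic methods are available. For general $c$, the existence theorems \cite{N1,N2,IILZ} and the combinatorial formula \cite{N3} concern formal series. In rank one, Lenells-Roussillon \cite{LR} defined candidate functions by an integral transform (see also \cite{LNR}) and verified their properties in the degenerate case. We know of no earlier proof of summability for generic $c$ and $N_a$.

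\subsection{Main results}\label{intro main}
Fix the orders of the poles and the number of regular punctures. Let $\mathcal S$ be the space of pairs $(W,P)$ with simple critical points and distinct values $v_a$ (see Section \ref{parameters}). Put
\[
d=\min_{a\neq a'}|\im(v_a-v_{a'})|,\qquad D=\min_{a\neq a'}|v_a-v_{a'}|.
\]
The components of $\{d>0\}$ are the \textit{Stokes chambers}. We assume $0<b<1$, which is the range $c>25$. At each regular puncture we assume
\begin{equation}\label{assume}
\alpha_z\in\R,\qquad \alpha_z<Q/2,\qquad -2\alpha_z\notin b\,\Z_{\geq0}+b^{-1}\Z_{\geq0}.
\end{equation}
In other words, $\Delta_z$ is real, smaller than $Q^2/4$, and not a degenerate weight. The momenta at the poles and the numbers $N_a$ are arbitrary complex numbers.

\begin{theorem}\label{main1}
Under these assumptions, there are constants $C,d_0$ and a holomorphic function $\F$ on $\{d>d_0\}\subset\mathcal S$ such that
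\begin{equation}\label{gevrey}
\Big|\F-\sum_{j<n}\F_j\Big|\leq C^{n+1}\,n!\,D^{-n}\qquad(n\geq0).
\end{equation}
No other holomorphic function on this set satisfies an estimate of this form.
\end{theorem}

The constants do not depend on the point of $\mathcal S$, so the estimate is uniform as one goes to infinity along the walls of a chamber. This uniformity gives the following.

\begin{theorem}\label{main2}
Suppose moreover that the differences $v_a-v_{a'}$ are purely imaginary. Then $\mathcal B(\zeta)=\sum_{j\geq1}\F_j\zeta^{j-1}/(j-1)!$ converges near $0$ and extends holomorphically, with at most exponential growth, to a half-strip around $[0,\infty)$. For sufficiently large $\re t$,
\[
\F(tW,P)=1+\int_0^\infty e^{-t\zeta}\,\mathcal B(\zeta)\,d\zeta .
\]
\end{theorem}

After rotating $W$, the theorem applies whenever the $v_a$ lie on a line. In particular, the four series \eqref{four} are Borel summable for $\arg t=\pm\pi/2$. Since the $\F_j$ are polynomials in the parameters, we also get a bound for every central charge.

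\begin{corollary}\label{main3}
For all complex $b\neq0$, $\alpha_z$, $N_a$ and each point of $\mathcal S$, there is a constant $C$ with $|\F_j|\leq C^{j+1}j!$.
\end{corollary}

\subsection{Screening integrals with complex exponents}\label{intro method}
On a real interval, the integral \eqref{DF} is the $N$-th moment of the mass of a Gaussian multiplicative chaos, and this moment also makes sense for complex $N$. This is the basis of \cite{FLR,RZ} for the Selberg integral and of \cite{GRSS} for regular blocks on the torus. It parallels the use of positive screening operators by Teschner \cite{T}.

On steepest descent paths, the required covariance $-2\log(x-x')$ is complex. A complex mass could not be raised to a complex power. We therefore keep the masses positive and put all phases into a complex Gaussian measure, which exists because the logarithmic energy is positive.

The main difficulty is that the paths are infinite and run parallel to each other, so that this measure has infinite total variation. We truncate the paths at $W=v_a+L$ and prove that the total variation is at most $e^{C(1+L/d)}$ (Section \ref{estimates}). For large $d$ this is beaten by the weight $e^{-L}$. Both the existence of $\F$ and the estimate \eqref{gevrey} follow from this bound (Section \ref{analytic}).

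\subsection{Notations}
A function on a disjoint union of intervals $I_a$ has components $f_a$, and a kernel has components $k_{aa'}$. We omit the indices when the arguments determine them. The symbol $\delta$ denotes the kernel $\delta_{aa'}$. For a kernel $\K$ and densities $\mu,\mu'$, we write $\K(\mu,\mu')=\iint\K\,\mu\,\mu'$. We put $\F_0=1$.

The letter $C$ denotes constants which may change from line to line. In Sections \ref{estimates} and \ref{analytic} they depend on $b$, the $\alpha_z$, the orders of the poles, the number of punctures, and a compact set containing the exponents. They do not depend on $L$ or on the point of $\mathcal S$.

\section{Formal irregular conformal blocks}
In this section we define the series $\widehat\F$ and compare it with irregular vertex operators. Here $b\neq0$ and the momenta may be arbitrary complex numbers.

\subsection{Space of parameters}\label{parameters}
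Put $e_a=2$ and $\alpha_a=0$ if $z_a$ is a critical point. Put $e_a=1$ and $\alpha_a=\alpha_{z_a}$ if it is a regular puncture. Define $x_a(u)$ near $u=0$ by
\[
W(x_a(u))=v_a+u^{e_a},\qquad x_a(0)=z_a .
\]
A point of $\mathcal S$ includes a labelling of the nodes and, if $e_a=2$, a choice of the sign of $u$. By Riemann's existence theorem, the map $(v_a)$ from $\mathcal S$ to the space of distinct values is a covering modulo affine changes of $x$.

The steepest descent path of $z_a$ is parametrized by $u\in\R$ if $e_a=2$ and by $u\geq0$ if $e_a=1$. On it we put
\begin{equation}\label{omega}
\omega_a(du)=u^{-2b\alpha_a}e^{-u^{e_a}}du .
\end{equation}
We also define
\begin{equation}\label{kf}
\begin{aligned}
k_{aa'}(u,u')&=-2\log\big(x_a(u)-x_{a'}(u')\big)\qquad(a\neq a'),\\
k_{aa}(u,u')&=-2\log\frac{x_a(u)-x_a(u')}{u-u'},\\
f_a(u)&=(1+b^2)\log x_a'(u)+b\alpha_ak_{aa}(u,0)-2b\sum_{z\in P\setminus\{z_a\}}\alpha_z\log(x_a(u)-z).
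\end{aligned}
\end{equation}
In these formulas \textit{we subtract from each logarithm its value at the origin}. Up to a factor independent of the $u_i$, the integrand of \eqref{DF} is then
\begin{equation}\label{integrand}
\exp\Big(\frac{b^2}{2}\sum_{i,j}k(u_i,u_j)+\sum_if(u_i)\Big)\,{\prod_{i<j}}'\,|u_i-u_j|^{-2b^2}\prod_i\omega(du_i).
\end{equation}
The prime restricts the product to pairs attached to the same node.

\subsection{Local models}
Consider one node, with data $e,\alpha,N$. Put $p_0=N$. For $j\geq1-e$, define an operator on $\C[p_1,p_2,\dots]$ by
\[
\mathcal L_j=\big((1+b^2)(j+1)-2b\alpha\big)p_j-b^2\sum_{l=0}^jp_lp_{j-l}-e\,p_{j+e}+\sum_{l\geq1}l\,p_{j+l}\frac{\partial}{\partial p_l}.
\]
The first two terms are absent for $j=-1$. We set $\deg p_l=l$.

\begin{lemma}\label{model}
There is a linear form $\langle\cdot\rangle$ with $\langle1\rangle=1$ which vanishes on the images of all $\mathcal L_j$. Every linear form vanishing on these images is a multiple of it. On a monomial of degree $n$, its value is a polynomial in $N$, $b\alpha$, $b^2$ of degree at most $3n$.
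\end{lemma}
\begin{proof}
The relation $\langle\mathcal L_jG\rangle=0$ expresses $\langle p_{j+e}G\rangle$ through values in lower degree. This gives uniqueness and the polynomial form.

Suppose that $N\in\Z_{\geq0}$, $b^2<0$ and $b\alpha\leq0$. Put $p_l=\sum u_i^l$ and take the normalized expectation for $\prod_{i<j}|u_i-u_j|^{-2b^2}\prod\omega(du_i)$. Integration by parts with the vector field $u^{j+1}\partial_u$ gives the relations. They are polynomial identities, so they hold for all parameters.
\end{proof}

Replacing $W$ by $tW$ replaces $u$ by $t^{-1/e_a}u$ in $k$ and $f$. The exponential in \eqref{integrand} then becomes a power series in $t^{-1/2}$. Its coefficients are polynomials in the power sums $p_{a,l}$ of the variables attached to the nodes, where $p_{a,0}=N_a$.

\begin{definition}\label{def formal}
The \textit{formal irregular conformal block} $\widehat\F(t)=\sum\F_jt^{-j}$ is the result of applying $\bigotimes_a\langle\cdot\rangle_a$ to this series.
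\end{definition}

Half-integral powers do not occur, because $\langle\cdot\rangle_a$ vanishes in odd degree when $e_a=2$. We have $\F_j(tW)=t^{-j}\F_j(W)$. By Lemma \ref{model}, $\F_j$ is a polynomial of degree $O(j)$ in $N_a$, $b\alpha_z$ and $b^2$.

\begin{example}
Let $W=x$ and $P=\{0,1\}$. With $\beta_a=\alpha_a+bN_a$, we have $\langle p_1\rangle_a=\beta_a(Q-\beta_a)-\Delta_a$ and $\F_1=2b\,(\beta_1\langle p_1\rangle_0-\beta_0\langle p_1\rangle_1)$.
\end{example}

\subsection{Irregular vertex operators}
Let $M_\Lambda^{[r]}$ be the Virasoro module induced from a vector with $L_n|\Lambda\rangle=\Lambda_n|\Lambda\rangle$ for $n\geq r$, where $\Lambda_{2r}\neq0$ and $\Lambda_n=0$ for $n>2r$. By \cite[Theorem 2.12]{N1}, given $\Lambda$, $\Delta$ and $\beta_r$, there is a unique formal operator $\mathcal V(w)\colon M^{[r]}_\Lambda\to M^{[r]}_{\Lambda'}$ of the form
\[
[L_n,\mathcal V(w)]=w^n(w\partial_w+(n+1)\Delta)\mathcal V(w),\quad
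\mathcal V(w)|\Lambda\rangle=w^{\beta_0}e^{\sum_{j=1}^r\beta_jw^{-j}}\big(|\Lambda'\rangle+O(w)\big).
\]
Its coefficients are polynomials in $c,\Delta,\beta_r,\Lambda,\Lambda_{2r}^{-1}$. The Painlev\'e V block is $\langle\Delta_0|\mathcal V(w)|\Lambda\rangle$ with $r=1$. The Painlev\'e IV block is $\langle0|\mathcal V(w)|\Lambda\rangle$ with $r=2$ and $\Lambda_3=0$. The following is the free field description of \cite{GT,N1} in our notation.

\begin{proposition}\label{nagoya}
After division by their leading terms, these blocks are the series $\widehat\F(t)$ for $(x,\{0,1\})$ and $(x^2,\{1\})$, respectively. Here $t$ is proportional to $w^{-r}$, $\Delta=\Delta_1$, and $(\Lambda_r,\beta_r)$ is an invertible affine function of $(N_0,N_1)$.
\end{proposition}
\begin{proof}
By polynomiality, we may assume that $N_0,N_1\in\Z_{\geq0}$ and that $b^2$ and the $b\alpha_z$ are large and negative. The Fock module generated by a coherent state of rank $r$ is isomorphic to $M^{[r]}_\Lambda$ (see \cite[Section 6.2]{IS}; the argument does not depend on the zero mode).

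Insert at $x=1/w$ the free field exponential of momentum $\alpha_1$, together with $N_1$ screening currents integrated along the steepest descent path from this point. The screening currents commute with the Virasoro algebra up to total derivatives, and the boundary terms vanish. Hence the expansion at $w=0$, divided by its leading coefficient, has the two defining properties of $\mathcal V(w)$, with $\beta_r$ proportional to $\alpha_1+bN_1$. By uniqueness it equals $\mathcal V(w)$.

The remaining $N_0$ integrations give the invariant pairing with the Verma module or the vacuum module, which is unique up to a scalar. Charge conservation makes $\Lambda_r$ a non-constant affine function of $N_0+N_1$. Rescaling $x$ by $1/w$ gives Definition \ref{def formal}.
\end{proof}

\section{Complex Gaussian measures}
In this section we define the integral of \eqref{integrand} over compact intervals for complex numbers of variables. From now on $0<b<1$, and \eqref{assume} holds.

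\subsection{Admissible covariances}
Let $I=\bigsqcup_aI_a$ be a disjoint union of compact intervals. For a smooth symmetric complex kernel $k$ on $I$, put
\[
\K(u,u')=-2\delta_{aa'}\log|u-u'|+k(u,u').
\]
We call $k$ \textit{admissible} if there is $\gamma>0$ such that
\begin{equation}\label{adm}
\Big(\int\varphi\,\mu\Big)^2\leq\gamma\,\|\varphi\|_{H^1}^2\,\re\K(\mu,\mu)
\end{equation}
for all smooth real functions $\varphi$ and densities $\mu$. This condition is open with respect to the norm of $k$ in $H^1\otimes H^1$, and it passes to subintervals.

If it holds, $\re\K$ is the covariance of a real Gaussian field. Its Cameron-Martin space $H$ contains $H^1(I)$, and $\|\varphi\|_H^2\leq\gamma\|\varphi\|_{H^1}^2$. Hence $\im k\in H\otimes H$ defines a self-adjoint Hilbert-Schmidt operator $B$ on $H$. The next lemma is a classical computation (cf. \cite{Cam}).

\begin{lemma}\label{gauss}
Let $k$ be admissible and let $m$ be a smooth complex function. There is a unique complex measure $\nu_{k,m}$ on real distributions $X$ such that
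\[
\int e^{iX(\mu)}d\nu_{k,m}=\exp\Big(i\int m\mu-\frac12\K(\mu,\mu)\Big).
\]
It satisfies
\[
|\nu_{k,m}|\leq\det(1+B^2)^{1/4}\,e^{\|\im m\|_H^2/2}\;\nu_{k^\sharp,m^\sharp},
\]
where $\nu_{k^\sharp,m^\sharp}$ is the real Gaussian probability measure given by
\begin{align*}
k^\sharp(u,u')&=\re k(u,u')+\big(\im k(u,\cdot),\im k(u',\cdot)\big)_H,\\
m^\sharp(u)&=\re m(u)+\big(\im k(u,\cdot),\im m\big)_H .
\end{align*}
\end{lemma}
\begin{proof}
Take an orthonormal basis $\varphi_j$ of $H$ with $B\varphi_j=\lambda_j\varphi_j$. Write $\im m=\sum m_j\varphi_j$ and $X=\re m+\sum\xi_j\varphi_j$. Give $\xi_j\in\R$ the complex measure
\[
\nu_j=\frac{1}{\sqrt{2\pi(1+i\lambda_j)}}\exp\Big(-\frac{(\xi-im_j)^2}{2(1+i\lambda_j)}\Big)d\xi ,
\]
which has integral $1$. We have
\[
\re\frac{(\xi-im_j)^2}{1+i\lambda_j}=\frac{(\xi-\lambda_jm_j)^2}{1+\lambda_j^2}-m_j^2 .
\]
Thus $|\nu_j|$ is $\|\nu_j\|=(1+\lambda_j^2)^{1/4}e^{m_j^2/2}$ times the normal law of mean $\lambda_jm_j$ and variance $1+\lambda_j^2$.

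Under the product of these laws, $X$ has the law $\nu_{k^\sharp,m^\sharp}$. The phases $d\nu_j/d|\nu_j|$ are independent, with expectations $\|\nu_j\|^{-1}$. Since $\prod\|\nu_j\|$ converges, the product of the phases converges in $L^2$. Hence $\bigotimes\nu_j$ exists, and its image under $X$ has the stated properties. A measure is determined by its Fourier transform.
\end{proof}

\subsection{Multiplicative chaos}
Suppose first that $k$ and $m$ are real. By \eqref{adm} and the Feldman-H\'ajek theorem, the measures $\nu_{k,m}$ are mutually equivalent. Let $X_\varepsilon$ be a mollification of $X$. We use the following standard facts \cite{Kah,BP,RZ}.
\begin{itemize}
\item A constant multiple of $\varepsilon^{b^2}e^{bX_\varepsilon}du$ converges in probability to a positive random measure $e^{bX}du$, with $\E\,e^{bX(u)}=e^{bm(u)+b^2k(u,u)/2}$.
\item The mass of an interval has negative moments of all orders.
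\item If $\alpha<Q/2$, then $\int_0^1u^{-2b\alpha}e^{bX}du$ is almost surely finite.
\item (Kahane's inequality) For a chaos with fixed expectation, the expectation of a convex function of the mass increases when the covariance increases pointwise.
\end{itemize}
Thus $e^{bX}du$ is one measurable function of $X$. By Lemma \ref{gauss}, it is also defined almost everywhere for complex $k$ and $m$.

Assume that $[\frac12,1]\subset I_a$, and that $I_a\subset[0,\infty)$ if $e_a=1$. For $E\subset I_a$, put $M_a(E)=\int_Ee^{bX}\omega_a$. Put $M_*=\min_aM_a([\frac12,1])$.

\begin{lemma}\label{moments}
Suppose that $k,m$ are real, and that $|k|$, $|m|$ and $\log(2+|u|)$ are at most $R$. Then for $s\geq0$,
\[
\E\,M_*^{-s}\leq e^{CR},\qquad \E\big[M_*^{-s}M_a(E)\big]\leq e^{CR}\,\omega_a(E),
\]
where $C$ may depend on $s$.
\end{lemma}
\begin{proof}
On $[\frac12,1]$, the covariance is at most $-2\log|u-u'|+R$. This is the covariance of a fixed field plus an independent constant of variance $R$. Kahane's inequality gives the first bound.

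By the Cameron-Martin formula, the second expectation is the integral over $u\in E$, against $\omega_a$, of $\E\,e^{bX(u)}$ times the expectation of $M_*^{-s}$ for the field $X+b\K(u,\cdot)$. Since $\K\geq-CR$, the first bound applies.
\end{proof}

\subsection{Complex powers of screening charges}
\begin{definition}
Let $\re N_a'\leq0$, and suppose that $k+\Lambda\delta$ is admissible for some real number $\Lambda$. For a smooth complex function $f$, put
\[
\Phi_I(k,f)=e^{-\frac12b^2\Lambda\sum_aN_a'^2}\int\prod_aM_a(I_a)^{N_a'}\;d\nu_{k+\Lambda\delta,\,f/b}.
\]
\end{definition}
The integral converges by Lemmas \ref{gauss} and \ref{moments}. Increasing $\Lambda$ adds an independent Gaussian constant to $X$ on each $I_a$, so $\Phi_I$ does not depend on $\Lambda$. If the exponents were positive integers, a formal expansion of the powers would give the integral of \eqref{integrand}.

\begin{lemma}\label{holo}
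If $k$ and $f$ depend holomorphically on parameters, then so does $\Phi_I(k,f)$. It is holomorphic in the exponents for $\re N_a'<0$ and continuous for $\re N'_a\leq0$. Moreover:
\begin{enumerate}
\item adding a constant $s$ to $f_a$ multiplies $\Phi_I$ by $e^{sN_a'}$;
\item the derivative of $\Phi_I$ with respect to $k$ in the direction $\varphi\otimes\varphi$ is $b^2/2$ times its second derivative with respect to $f$ in the direction $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $F=e^{iX(\mu)}$, the integral $\int F\,d\nu$ is holomorphic and satisfies (2). The total variation of $\nu$ is locally bounded in the parameters. By Vitali's theorem, both properties pass to bounded pointwise limits of functions $F$. By the monotone class theorem, they hold for all bounded measurable $F$.

The function $\prod M_a(I_a)^{N_a'}$ is locally bounded in $L^2(|\nu|)$ by Lemma \ref{moments}, so they hold for it by truncation. The assertion on the exponents follows by dominated convergence. Property (1) is clear for real $s$, and follows for complex $s$ by holomorphy.
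\end{proof}

\section{Estimates along steepest descent paths}\label{estimates}
In this section we apply the construction to the functions $k$ and $f$ of \eqref{kf}, and bound $\Phi_I$ in terms of the length of the paths.

\subsection{Uniform coordinates}
Fix a constant $A\geq80$, and let $L\geq2$. Suppose that $D\geq AL$ or $d\geq1$. Put
\[
\rho=\begin{cases}AL&(D\geq AL),\\ d&(\text{otherwise}),\end{cases}\qquad \ell=1+L/\rho .
\]
Then $1\leq\rho\leq AL$. Introduce a coordinate $\sigma$ by
\[
u_a(\sigma)^{e_a}=\rho\,g_a(\sigma),\qquad
g_a(\sigma)=\begin{cases}\sigma&(e_a=1),\\ \sqrt{1+\sigma^2}-1&(e_a=2),\end{cases}
\]
with $u_a'(0)>0$. On the strip $|\im\sigma|<\frac14$, the function $u_a$ is holomorphic and injective, and $|g_a'|\leq1$.

Let $J_a^+$ be the real $\sigma$-interval corresponding to the part $u^{e_a}\leq AL/40$ of the path. Its length is at most $C\ell$. Let $\Sigma_a\subset\C$ be its open $\frac14$-neighbourhood.

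The sets $v_a+\rho g_a(\Sigma_a)$ lie in disjoint convex sets. Indeed, if $\rho=AL$, then $|\sigma|<\frac12$ on $\Sigma_a$, and they lie in the discs of radius $D/2$ about the $v_a$. If $\rho=d$, they lie in the horizontal strips of half-width $d/4$. Consequently the maps
\[
y_a(\sigma)=x_a(u_a(\sigma))
\]
are holomorphic and injective on $\Sigma_a$. Their images are disjoint, and $y_a$ omits $P\setminus\{z_a\}$. In this section, all derivatives and Sobolev norms refer to $\sigma$.

\begin{lemma}\label{distortion}
Consider the functions $k$,
\[
\theta_a=\log\frac{u_a(\sigma)-u_a(\sigma')}{u_a'(0)(\sigma-\sigma')},\qquad
\psi_{a,z}=\log\frac{y_a(\sigma)-z}{z_a-z}\quad(z\in P\setminus\{z_a\}).
\]
On the $\frac18$-neighbourhoods of the $J_a^+$, their imaginary parts and their derivatives of each positive order are bounded by $C$, and their real parts are bounded by $C\ell$. Moreover, for $\sigma'\in J_{a'}^+$,
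\begin{equation}\label{L2}
\int_{J_a^+}\big|\partial_\sigma^i\partial_{\sigma'}^j\im k(\sigma,\sigma')\big|^2d\sigma\leq C\qquad(i=1,2,\ j=0,1).
\end{equation}
\end{lemma}
\begin{proof}
Fix $\sigma'$. Up to a constant factor, each of these functions is $\log\chi(\sigma)$, where $\chi$ is holomorphic and non-vanishing on $\Sigma_a$, and is algebraic of degree bounded in terms of $\deg W$.

On a segment in $\Sigma_a$, the function $\chi/\bar\chi$ is algebraic of bounded degree in the real parameter. So it is constant or takes each value a bounded number of times. Hence \textit{the total variation of $\arg\chi$ along every segment is at most $C$}. The same holds with $\sigma$ and $\sigma'$ exchanged.

The domains are convex and the functions vanish at the origin, so their imaginary parts are bounded. Interior estimates for harmonic functions bound the derivatives, and integration bounds the real parts.

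Finally, $\partial_{\re\sigma}\im k$ is harmonic in each variable, and its $L^1$-norm along each horizontal segment is at most $C$. Its derivatives at a point are bounded by its $L^1$-norm on a bidisc of radius $\frac18$. By Fubini's theorem they have bounded $L^1$-norms on $J_a^+$. Since they are also bounded, we obtain \eqref{L2}.
\end{proof}

In particular, $|k|$ and $|f|$ are at most $C\ell$.

\subsection{Positivity}
Let $J_a\subset J_a^+$ be intervals such that $I_a=u_a(J_a)$ contains the part $u^{e_a}\leq L/2$ of the path. Then $J_a\supset[0,1/(2A)]$.

\begin{lemma}\label{positive}
There is $\Lambda\leq C(\ell+\log L)$ such that $k+\Lambda\delta$ satisfies \eqref{adm} with $\gamma\leq C$. For each finite pole $z$, the function with components $\re\psi_{a,z}$ has squared norm at most $C\ell$ in the corresponding space $H$.
\end{lemma}
\begin{proof}
Regard densities on $I$ as measures on the arcs $\Gamma_a=y_a(J_a)\subset\C$. Let $\varrho_a$ be the uniform probability measure on $[0,1/(2A)]\subset J_a$. Write $\mu=\mu^0+\sum q_a\varrho_a$, where $\mu^0$ has mass zero on each arc.

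On $\Gamma_a\times\Gamma_{a'}$, the real part of the covariance is $-2\log|y-y'|$ plus a constant. Hence $\mathcal E=\re\K(\mu^0,\mu^0)$ is $(4\pi)^{-1}$ times the Dirichlet integral of the potential of $\mu^0$. For compactly supported functions $\phi$ on $\C$, this gives
\begin{equation}\label{energy}
\Big(\int\phi\,d\mu^0\Big)^2\leq\frac{\mathcal E}{4\pi}\int_\C|\nabla\phi|^2 .
\end{equation}
A function $\varphi\in H^1(J_a)$ extends to a compactly supported function on $\Sigma_a$ with Dirichlet integral at most $C\|\varphi\|_{H^1}^2$. Transport these extensions by the conformal maps $y_a$, whose images are disjoint. Then \eqref{energy} gives
\begin{equation}\label{ext}
\Big(\int\varphi\,\mu\Big)^2\leq C\|\varphi\|_{H^1}^2(\mathcal E+|q|^2).
\end{equation}

Next let $V(y)=-2\int\log|y-y'|\,d\varrho(y')$, where $\varrho$ is one of the $\varrho_a$ or the unit mass at a finite pole. By Lemma \ref{distortion}, $V$ has oscillation at most $C\ell$ on each arc. So the set $T=\bigcup_aV(\Gamma_a)\subset\R$ has measure at most $C\ell$. Put $\phi=\int_{-\infty}^V1_T$. This function has compact support, and it differs from $V$ by a constant on each arc. Since $-\Delta V=4\pi\varrho$, we have
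\[
\int|\nabla\phi|^2=\int\nabla\phi\cdot\nabla V=4\pi\int\phi\,d\varrho\leq4\pi|T| .
\]
Hence \eqref{energy} yields
\begin{equation}\label{cross}
\Big(\int V\,d\mu^0\Big)^2\leq C\ell\,\mathcal E .
\end{equation}

Now let $\K$ be the covariance attached to $k+\Lambda\delta$. By Lemma \ref{distortion} and $1\leq\rho\leq AL$, we have $\re\K(\varrho_a,\varrho_{a'})=\Lambda\delta_{aa'}+O(\log L)$. Therefore
\[
\re\K(\mu,\mu)\geq\mathcal E-C|q|\sqrt{\ell\,\mathcal E}+(\Lambda-C\log L)|q|^2\geq\tfrac12\mathcal E+|q|^2
\]
for a suitable $\Lambda\leq C(\ell+\log L)$. Together with \eqref{ext}, this proves the first assertion. The second follows from \eqref{cross} in the same way, since $\re\psi_{a,z}$ is bounded on the support of $\varrho_a$.
\end{proof}

\subsection{Total variation}
It is essential below that the next bound is linear in $\ell$.

\begin{lemma}\label{det}
For the kernel of Lemma \ref{positive}, we have $\log\det(1+B^2)\leq C\ell$.
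\end{lemma}
\begin{proof}
Let $B_1$ be the operator on $H^1$ defined by $\im k\in H^1\otimes H^1$, and let $s_1\geq s_2\geq\cdots$ be its singular values. By Lemma \ref{positive}, those of $B$ are at most $Cs_j$. Lemma \ref{distortion} gives $s_1\leq C\ell$.

Let $\Pi_j$ be piecewise linear interpolation with $j$ equal steps on each $J_a$. Its rank is at most $Cj$, and $\|\varphi-\Pi_j\varphi\|_{H^1}\leq C(\ell/j)\|\varphi'\|_{H^1}$. Apply this in the variable $\sigma$, use \eqref{L2}, and integrate over $\sigma'$. We obtain
\[
\sum_{i>Cj}s_i^2\leq\|B_1-\Pi_jB_1\|_{\mathrm{HS}}^2\leq C\ell^3/j^2 .
\]
Hence $s_j^2\leq C(\ell/j)^3$ for all $j$. Finally, $\sum_j\log(1+C\ell^3/j^3)\leq C\ell$.
\end{proof}

\begin{proposition}\label{bound}
Let $\tilde f$ be smooth on $I$. Suppose that $|\re(\tilde f-f)|\leq C(\ell+\log L)$, and that $\im(\tilde f-f)$ and its derivative are bounded by $C$. Then
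\[
|\Phi_I(k,\tilde f)|\leq L^Ce^{C\ell}.
\]
Removing a short interval $E$ from an end $u\neq0$ of $I_a$ changes $\Phi_I(k,\tilde f)$ by at most $L^Ce^{C\ell}\omega_a(E)$.
\end{proposition}
\begin{proof}
In \eqref{kf}, only the momenta at the poles can be non-real. So Lemmas \ref{distortion} and \ref{positive} give
\[
\|\im\tilde f\|_H^2\leq C\ell,\qquad\|\im k(\sigma,\cdot)\|_H^2\leq C\ell .
\]
By Lemmas \ref{gauss} and \ref{det}, the measure in the definition of $\Phi_I$ is dominated by $e^{C\ell}\nu_{k^\sharp,m^\sharp}$, where $|k^\sharp|,|m^\sharp|\leq C(\ell+\log L)$. The integrand is bounded by $M_*^{-s}$ with $s=-\sum\re N_a'$, so Lemma \ref{moments} gives the first assertion.

The measure for the smaller intervals is the image of the measure for $I$ under restriction. The two integrands differ by at most $|N_a'|M_*^{-s-1}M_a(E)$. Lemma \ref{moments} now gives the second assertion.
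\end{proof}

\section{Analytic irregular conformal blocks}\label{analytic}
In this section we construct $\F$ and prove the results of Section \ref{intro main}.

\subsection{Truncated screening integrals}
Write $N_a=N_a'+h_a$ with $h_a\in\Z_{\geq0}$ and $\re N_a'<0$. Put $A=40(2+\max h_a)$. We realize $N_a'$ screening charges by the chaos on the interval $I_a=\{u^{e_a}\leq L\}$ of the path. The other $h_a$ are ordinary integrals over nested contours $\gamma_{a,1},\dots,\gamma_{a,h_a}$ in $u_a(\Sigma_a)$, as in \cite{Fel}:
\begin{itemize}
\item If $e_a=2$, then $\gamma_{a,j}$ runs from $-\sqrt{(j+1)L}$ to $\sqrt{(j+1)L}$ in the upper half plane, above the preceding contours.
\item If $e_a=1$, then $\gamma_{a,j}$ is a counterclockwise loop based at $(j+1)L$ which surrounds $I_a$ and the preceding loops.
\end{itemize}
Denote the variables on these contours by $\eta_i$, numbered from the inside out. Put $\K(\eta,u)=k(\eta,u)-2\delta_{aa'}\log(\eta-u)$.

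\begin{definition}
The \textit{truncated screening integral} is
\begin{multline*}
\ZZ_L(k,f)=\int\Phi_I\Big(k,\,f+b^2\sum_i\K(\eta_i,\cdot)\Big)\\
\times\exp\Big(\frac{b^2}2\sum_{i,j}k(\eta_i,\eta_j)+\sum_if(\eta_i)\Big){\prod_{i<j}}'(\eta_j-\eta_i)^{-2b^2}\prod_i\omega(d\eta_i).
\end{multline*}
The logarithms of $\eta_i$, $\eta_i-u$ and $\eta_j-\eta_i$ are taken real at the right end points of the arcs and at the initial points of the loops.
\end{definition}

By Lemma \ref{holo}, the contours may be deformed with their end points fixed. Properties (1) and (2) of that lemma hold for $\ZZ_L$ as well, with $N_a$ in place of $N_a'$. This is seen by differentiating the formula. For the functions \eqref{kf} we simply write $\ZZ_L$. It is holomorphic on the part of $\mathcal S$ where $d>1$ or $D>AL$.

\begin{proposition}\label{endpoint}
There is $d_0\geq1$ with the following property. If $d\geq d_0$ or $D\geq AL$, then moving a non-zero end point of an interval or a contour by a sufficiently small real number $\varepsilon$ changes $\ZZ_L$ by at most $C|\varepsilon|e^{-L/2}$. This remains true if we add to $f_a$ a holomorphic function bounded by $C$ on $u_a(\Sigma_a)$. Moreover, $|\ZZ_2|\leq C$ if $d\geq d_0$ or $D\geq2A$.
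\end{proposition}
\begin{proof}
In the $\sigma$-plane, successive end points are at distance at least $L/\rho\geq1/A$. Fix a small $\tau>0$. Take for $\gamma_{a,j}$ a rectangular path in the $\sigma$-plane at height $j\tau$. For a loop, let it return at height $-j\tau$ after crossing the real axis at $-j\tau$.

On these paths $-\re u^{e_a}\leq2h_a\tau\rho\leq2h_a\tau AL$. We choose $\tau$, depending only on the $h_a$, so that the product of any number of the factors $|e^{-\eta_i^{e_a}}|$ is at most $e^{L/8}$.

The contours stay at $\sigma$-distance at least $\tau$ from one another and from the $J_a$. By Lemma \ref{distortion}, the function $f+b^2\sum\K(\eta_i,\cdot)$ satisfies the hypothesis of Proposition \ref{bound}, also after a bounded holomorphic function is added. The remaining factors and the lengths of the contours are at most $L^Ce^{C\ell}$.

At each non-zero end point, the density of $\omega_a$ is at most $L^Ce^{-L}$. Hence the change is at most
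\[
|\varepsilon|\,L^Ce^{C\ell+L/8-L}.
\]
Since $\ell\leq2+L/d_0$, this is at most $C|\varepsilon|e^{-L/2}$ when $d_0$ is large. The same estimates bound $\ZZ_2$.
\end{proof}

In particular, the limit
\[
\ZZ=\lim_{L\to\infty}\ZZ_L
\]
exists uniformly on $\{d>d_0\}$. It is holomorphic there, and also in the $N_a'$.

\subsection{Moments of the local models}
Consider a single node, that is, $(W,P)=(x^2,\emptyset)$ or $(x,\{0\})$. Then $k=f=0$ and $D=\infty$. We drop the index $a$ and put
\[
\Psi_L(s)=\ZZ_L\Big(0,\sum_{l=1}^{l_0}s_lu^l\Big),\qquad
\langle G\rangle_L=G(\partial_{s_1},\partial_{s_2},\dots)\Psi_L\big|_{s=0}
\]
for $G\in\C[p_1,p_2,\dots]$ and sufficiently large $l_0$.

\begin{lemma}\label{limit}
We have $\lim_{L\to\infty}\langle G\rangle_L=\G(N')\langle G\rangle$, where $\G$ is holomorphic on $\re N'<0$ and is not identically zero.
\end{lemma}
\begin{proof}
Proposition \ref{endpoint} applies on a polydisc $|s_l|\leq L^{-C}$. By Cauchy's inequalities, $\langle G\rangle_L$ converges. Let $\G$ be the limit for $G=1$.

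Let $\chi(u)=u+\varepsilon u^{j+1}$, where $j\geq1-e$ and $\varepsilon$ is small and real. Put $f_s=\sum s_lu^l$. Under the substitution $\chi$, the chaos $e^{bX}du$ becomes $\chi'(u)^{1+b^2}e^{bX\circ\chi}du$. Hence $\Psi_L(s)$, computed with the images of the interval and the contours under $\chi$, equals $\ZZ_L(k_\varepsilon,f_\varepsilon)$, where
\begin{align*}
k_\varepsilon&=-2\log\frac{\chi(u)-\chi(u')}{u-u'},\\
f_\varepsilon&=f_s\circ\chi+(1+b^2)\log\chi'-2b\alpha\log(\chi/u)-(\chi^e-u^e).
\end{align*}
Their derivatives at $\varepsilon=0$ are $-2\sum_{l=0}^ju^lu'^{\,j-l}$ and
\[
u^{j+1}f_s'+\big((1+b^2)(j+1)-2b\alpha\big)u^j-e\,u^{j+e}.
\]
By properties (1) and (2) of Lemma \ref{holo}, it follows that
\[
G(\partial_s)\,\partial_\varepsilon\ZZ_L(k_\varepsilon,f_\varepsilon)\big|_{\varepsilon=0,\,s=0}=\langle\mathcal L_jG\rangle_L .
\]
On the other hand, $\chi$ moves the end points by at most $|\varepsilon|L^C$, and it fixes $0$ when $e=1$. By Proposition \ref{endpoint}, the left side is at most $L^Ce^{-L/2}$. Hence the limiting linear form vanishes on the image of $\mathcal L_j$, and Lemma \ref{model} gives the formula.

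The convergence is uniform on compact subsets of $\re N'\leq0$. So $\G$ is continuous there, and it suffices to show that $\G(0)\neq0$. For $N'=0$ we have $\Phi_I=1$, and $\G(0)$ is an ordinary $h$-fold integral over infinite nested contours. It is an entire function of $b^2$ and $b\alpha$. When these are negative, we may collapse the contours onto the real axis.

Put $q=e^{-2\pi ib^2}$. The $j$-th contour contributes the factor $(1+q+\dots+q^{j-1})/j$, and for $e=1$ also the factor $q^{j-1}e^{-4\pi ib\alpha}-1$. What remains is the Mehta integral or the Laguerre form of the Selberg integral \cite{FW}. Up to a non-zero factor, it equals
\[
\prod_{j=1}^h\frac{\Gamma(1-jb^2)}{\Gamma(1-b^2)}\quad(e=2),\qquad
\prod_{j=1}^h\frac{\Gamma(1-jb^2)\,\Gamma(1-2b\alpha-(j-1)b^2)}{\Gamma(1-b^2)}\quad(e=1).
\]
By the reflection formula, $\G(0)$ is a nowhere vanishing multiple of
\[
\prod_{j=1}^h\frac{\Gamma(b^2)}{\Gamma(jb^2)}\quad(e=2),\qquad
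\prod_{j=1}^h\frac{\Gamma(b^2)}{\Gamma(jb^2)\,\Gamma(2b\alpha+(j-1)b^2)}\quad(e=1).
\]
These are non-zero for $b>0$ under the assumption \eqref{assume}.
\end{proof}

For general $(W,P)$, we put $\G=\prod_a\G_a(N_a')$.

\subsection{Gevrey expansion}
\begin{proposition}\label{expansion}
On $\{d>d_0\}$, we have $|\ZZ-\G\sum_{j<n}\F_j|\leq C^{n+1}n!D^{-n}$ for all $n\geq0$.
\end{proposition}
\begin{proof}
Fix a point with $d>d_0$. Let $\ZZ_L(\epsilon)$ be the truncated integral for $\epsilon^{-2}W$. It is obtained by substituting $\epsilon^{2/e_a}u$ for $u$ in $k$ and $f$. By Lemma \ref{holo}, it is holomorphic on the disc $|\epsilon|^2<D/(AL)$. This includes $\epsilon=0$, where it is a product of local models.

Each Taylor coefficient of $k$ and $f$ in $\epsilon$ is a polynomial. Properties (1) and (2) of Lemma \ref{holo} therefore show that the Taylor series of $\ZZ_L(\epsilon)$ is given by Definition \ref{def formal}, with $t=\epsilon^{-2}$ and with $\langle\cdot\rangle_{a,L}$ in place of $\langle\cdot\rangle_a$. By Lemma \ref{limit}, it converges coefficientwise to $\G\,\widehat\F(\epsilon^{-2})$ as $L\to\infty$.

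Put $Y_1=\ZZ_2$ and $Y_l=\ZZ_{l+1}-\ZZ_l$ for $l\geq2$. Put $R_l=(D/(A(l+1)))^{1/2}$. By Proposition \ref{endpoint},
\[
|Y_l(\epsilon)|\leq Ce^{-l/2}\qquad\text{for $|\epsilon|<R_l$, and also for $\epsilon=1$.}
\]
The Taylor coefficients of $Y_l$ thus satisfy $|Y_{l,j}|\leq Ce^{-l/2}R_l^{-j}$. We claim that
\[
\Big|Y_l(1)-\sum_{j<2n}Y_{l,j}\Big|\leq3Ce^{-l/2}(2/R_l)^{2n}.
\]
If $R_l\geq2$, this follows by summing the tail of the Taylor series. If $R_l<2$, it follows by estimating the terms on the left separately.

Summing over $l$, we obtain
\[
\Big|\ZZ-\G\sum_{j<n}\F_j\Big|\leq3C\Big(\frac{4A}{D}\Big)^n\sum_{l\geq1}(l+1)^ne^{-l/2}\leq C^{n+1}n!D^{-n}.\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}
We use the theorem of Nevanlinna and Sokal \cite{S}. Suppose that $\phi(t)$ is holomorphic for $\re t>t_0$ and satisfies
\[
\Big|\phi(t)-\sum_{j<n}a_jt^{-j}\Big|\leq C^{n+1}n!\,|t|^{-n}\qquad(n\geq0)
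\]
there. Then $\sum_{j\geq1}a_j\zeta^{j-1}/(j-1)!$ converges near $0$ and extends holomorphically, with at most exponential growth, to a half-strip around $[0,\infty)$. Its Laplace transform is $\phi-a_0$.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
If $\G\neq0$, put
\[
\F=\ZZ/\G .
\]
Then \eqref{gevrey} is Proposition \ref{expansion}.

In general, the zeros of each $\G_a$ are isolated by Lemma \ref{limit}. Choose a small circle around each $N_a'$ which avoids them, and define $\F$ as the Cauchy integral of $\ZZ/\G$ over the product of these circles. The estimate is uniform on this product, and the Cauchy integral reproduces the polynomials $\F_j$. So \eqref{gevrey} holds in this case too.

Suppose that the differences $v_a-v_{a'}$ are purely imaginary. For $\re t>0$, we have
\[
d(tW)=D(W)\re t,\qquad D(tW)=D(W)\,|t| .
\]
Hence $\phi(t)=\F(tW,P)$ satisfies the hypothesis of the theorem of Nevanlinna and Sokal for $\re t>d_0/D(W)$. This proves Theorem \ref{main2}.

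For uniqueness, let $\F'$ be another holomorphic function with an estimate of the form \eqref{gevrey}. By the argument just given, $\F'=\F$ at all points with $d>d_0$ and $\re v_a=0$ for all $a$. These points form the inverse image of an open part of $\prod_ai\R$ under a holomorphic submersion. Hence $\F'=\F$ near them. Each component of $\{d>d_0\}$ contains such a point, because we may move the $v_a$ horizontally and lift this motion to $\mathcal S$. Thus $\F'=\F$.
\end{proof}

In particular, $\F$ does not depend on the integers $h_a$ or on the signs of the coordinates $u$.

\begin{proof}[Proof of Corollary \ref{main3}]
Fix a point of $\mathcal S$. Take a compact real box, with non-empty interior, in the variables $N_a$, $b\alpha_z$, $b^2$, on which the assumptions of Theorem \ref{main1} hold. Apply the theorem to $tW$ and let $t\to\infty$ in a generic direction. This shows that each point of the box satisfies $|\F_j|\leq C^{j+1}j!$ for all $j$, with some integer $C$.

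For fixed $C$ this is a closed condition. By Baire's theorem, one $C$ works on a smaller box. By Chebyshev's inequality for polynomials, applied in each variable, a polynomial of degree $n$ which is bounded by $1$ on this box is bounded by $C_1^n$ at a given complex point. Since $\F_j$ has degree $O(j)$, the corollary follows.
\end{proof}

\section*{Concluding remarks}
The construction depends on the positivity of the masses $M_a$. This is why $c>25$ is required, and why the weights at the regular punctures are real. Outside this range we have proved only the bound of Corollary \ref{main3}. Irregular points of half-integral rank have no screening integral of the form \eqref{DF} and are not treated.

When the values $v_a$ are not collinear, Theorem \ref{main1} gives a canonical function in each Stokes chamber. It is the analytic continuation of the Borel sums at collinear values. We do not claim that it is itself a Borel sum in $t$.

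It remains to compute how these functions change from one chamber to the next, and to relate them to the expansions at $t=0$. In rank one, the expected answers are given in \cite{LNR,LR}.

\end{document}
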